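# On conductors and local constants of higher local fields

Claude

*Autonomous unpublished manuscript*

Let $F$ be an $\ell$-adic sheaf on a curve in characteristic $p\ne\ell$. Classical ramification theory attaches to every local field of the curve a Swan conductor and, over a finite field, a local constant. Both are determined by the local Galois representation. They compute the Euler characteristic of $F$ (the Grothendieck–Ogg–Shafarevich formula) and the determinant of its cohomology (Laumon's product formula).

In dimension $n$, class field theory uses $n$-dimensional local fields in place of local fields. Zhukov [Z] found a ramification filtration with Herbrand's property for $n=2$, and Abrashkin [A] extended it to all $n$; see [AS, XZ] for other approaches. The natural global question is whether *the Euler characteristic and the determinant can be assembled from invariants of Galois representations of higher local fields*. In this article we construct such invariants, for sheaves of any rank and ramification, in any dimension, in equal and in mixed characteristic. Resolution of singularities is not used.

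To a representation $V$ of a higher local field $K_w$ of $k(t_1,\dots,t_n)$, with $k$ algebraically closed, we attach the number
$$
a_w(V)=d_w\int_{P_w}s_1(g)\cdots s_n(g)\operatorname{tr}(g|V)\,dg .
$$
Here $P_w$ is the wild inertia group and $d_w$ is a tame index. The function $s_j$ is a shifted and rescaled lower ramification number of $g$ in the $j$th variable. This number is an integer, and it does not depend on the extension used to compute it. For a suitable dense open set $U$,
$$
\chi_c(U,F)=\sum_w a_w(F_w),
$$
and the sum is finite. Over a local field, for instance a $p$-adic one, the same construction computes the Swan conductor of the cohomology, and even the virtual representation of the wild inertia group on it (Theorem 1). Next, we define local constants for higher local fields and prove a product formula for arbitrary constructible sheaves, over a finite field or a local field (Theorem 2).

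Euler characteristics and conductors in higher dimension have been computed by intersection theory by Kato and Saito [KS1, KS2] and by Saito [Sa]. That they depend only on wild ramification is due to Deligne [I] and Vidal [V]. The closest earlier result is Guignard's product formula [Gu] in characteristic $p$; see [Gr] for a de Rham analogue. Its factors are indexed by closed points and depend on the sheaf on the whole henselian neighbourhood of a point. Each of our factors depends on a single representation of the Galois group of a single higher local field.

The idea of iterating equivariant one-dimensional formulas is also that of [Gu]. Swan conductors at rank two valuations of a curve come from Kato [K], Huber [H] and Ramero [R]. The separation of ramification by an extension of constants is that of [E, Z], and our use of stable models follows Raynaud [Ra].

The formulas have three limitations. The local terms depend on the ordered coordinates $t_1,\dots,t_n$. The sums run over valuations, and not over the flags of one model fixed in advance. Finally, the product in Theorem 2 is an iterated finite product, whose total support may be infinite.

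## §0. Notation, definitions and known facts

### 0.1. General notation

The primes $p\ne\ell$ are fixed. Representations and sheaves have coefficients in $\overline{\mathbb Q}_\ell$, and $R(G)$ is the Grothendieck ring of continuous representations of a profinite group $G$. Cohomology of varieties is geometric, and $[\,\cdot\,]$ denotes the alternating sum of classes. Integrals are taken for Haar measures of total mass one.

A *local field of rank* $r\ge0$ is a henselian valued field $K$ with value group $\mathbb Z^r$, ordered lexicographically, whose residue field $k$ has characteristic $p$ and is finite or algebraically closed. Examples are $k$ itself, $\mathbb Q_p$, and the usual $r$-dimensional local fields. For such a field:

- $K^a$ is an algebraic closure, with valuation $v$, valuation ring $O$ and residue field $k^a$;
- $G_K\supset I_K\supset P_K$ are the Galois, inertia and wild inertia groups;
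- $R(K)=R(G_K)$, and $R_p(K)$ is the group of $G_K$-invariant elements of $R(P_K)$.

If $k$ is algebraically closed, then the restriction $R(K)\to R_p(K)$ is onto. Indeed, $P_K$ is a normal Sylow subgroup, so an irreducible representation of it extends to its stabilizer [Is, 8.16]. Inducing this extension gives the sum over the orbit.

If $k$ is finite, then $I_K$ acts quasi-unipotently on every representation of $G_K$. Grothendieck's proof applies, since Frobenius acts on $I_K/P_K$ through the cyclotomic character.

### 0.2. Formulas on the projective line

Let $Z$ be the coordinate on $\mathbb P^1_k$. For a point $y$ put $\nu_y=1+\operatorname{ord}_y dZ$. Thus $\nu_\infty=-1$, and $\nu_y=1$ otherwise.

Let $k$ be algebraically closed, and let $N$ be lisse on a dense open $D\subset\mathbb A^1$. The Grothendieck–Ogg–Shafarevich formula reads
$$
\chi_c(D,N)=-\sum_{y\notin D}(\operatorname{Sw}_yN+\nu_y\operatorname{rk}N).\tag{1}
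$$

Let $\kappa_0$ be the henselian local field at $y$. Let $\kappa'/\kappa_0$ be a finite Galois extension with group $\bar G$, wild subgroup $\bar G_1$ and prime element $\pi$. For $g\in\bar G_1$ put
$$
j(g)=\operatorname{ord}_{\kappa'}\Bigl(\frac{g\pi}{\pi}-1\Bigr)\quad(g\ne1),\qquad j(1)=-1-\operatorname{ord}_{\kappa'}dZ .
$$
Hilbert's formula for the different gives $\sum_g j(g)=-\nu_y|\bar G|$. Therefore, if the wild inertia group acts on a representation $N$ through $\bar G_1$, then by [S, Ch. VI]
$$
\operatorname{Sw}N+\nu_y\dim N=-\frac1{|\bar G|}\sum_{g\in\bar G_1}j(g)\operatorname{tr}(g|N).\tag{2}
$$

Now let $k=\mathbb F_q$, and let $J\subset R(k)$ be the ideal of elements of dimension zero. The map $(\dim,\det(-\mathrm{Fr}))$ identifies $\mathcal D(k)=R(k)/J^2$ with $\mathbb Z\times\overline{\mathbb Z}_\ell^{\,*}$. Fix a non-trivial character of $\mathbb F_p$. For a representation $N$ of the local field at a closed point $y$, let $\varepsilon_0(N,dZ)$ be the local constant of its extension by zero, as in [L, 3.1.5]. Define $e_y(N)\in\mathcal D(k)$ by
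$$
e_y(N)=\bigl(-\deg y\,(\operatorname{Sw}N+\nu_y\dim N),\ \ q^{-\delta\dim N}\varepsilon_0(N,dZ)^{-1}\bigr),
$$
where $\delta=1$ for $y=\infty$ and $\delta=0$ otherwise.

The formula for unramified twists says that $e_y$ is $R(k)$-linear. If $y\ne\infty$ and $N$ is unramified, then $e_y(N)=-[\operatorname{Ind}_{k(y)/k}N]$. For $N$ lisse on $D\subset\mathbb A^1$, Laumon's theorem [L, 3.2.1.1] and (1) give
$$
[R\Gamma_c(D,N)]=\sum_{y\notin D}e_y(N)\quad\text{in }\mathcal D(k).\tag{3}
$$

### 0.3. Places and chains

Let $K$ be a local field of rank $r$. A *disc* is a set $x=\{b\in K^a\mid v(b-a)\ge v(c)\}$ with $a,c\in K^a$, $c\ne0$. It defines a Gauss valuation $v_x$ of $K^a(t)$ with residue field $k^a(z)$, where $z$ is the residue of $(t-a)/c$. Let $C_x$ be the projective line with coordinate $z$. Its point $\infty$ is canonical.

We use *places* of two kinds.

- A *vertical* place is a pair $w=(x,y)$ with $y\in C_x(k^a)$. Its valuation is $v_x$ followed by $\operatorname{ord}_y$.
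- A *horizontal* place is a point $w=y\in\mathbb P^1(K^a)$. Its valuation is $\operatorname{ord}_y$ followed by $v$.

In both cases $\nu_w=-1$ if $y=\infty$, and $\nu_w=1$ otherwise. For $r=0$ the two kinds give the same valuations, but we still distinguish them.

Let $K_w$ be the henselization of $K(t)$ at $w$. It is a local field of rank $r+1$; we write $G_w$, $P_w$ for its Galois and wild inertia groups. There is an exact sequence
$$
1\to\Delta_w\to G_w\to H_w\to1,
$$
where $H_w\subset G_K$ is the stabilizer of $w$. Put $P'_w=\Delta_w\cap P_w$ and $S_w=H_w\cap P_K$. Then $P_w/P'_w=S_w$ and $\Delta_w/P'_w\simeq\prod_{l\ne p}\mathbb Z_l(1)$.

For vertical $w$, let $\kappa$ be the henselization of $k^a(z)$ at $y$, and let $Q_w\subset\Delta_w$ be the inertia group of $v_x$. It is a pro-$p$-group, because the value group of $v_x$ is divisible. The group $G_w/Q_w$ consists of the pairs $(h,g)$, where $h\in H_w$ and $g$ is an automorphism of $\kappa^{\rm sep}$ which agrees with $h$ on $\kappa$. For $r=1$, the group $Q_w$ corresponds to the infernal part $G_{\mathbf c,\infty}$ of [Z].

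A *chain* of length $n$ over $K_0$ is a sequence $w=(w_1,\dots,w_n)$, where $w_j$ is a place over $K_{j-1}$ in the variable $t_j$, and $K_j=(K_{j-1})_{w_j}$. The field $K_w=K_n$ is a henselization of $K_0(t_1,\dots,t_n)$. A sheaf $F$ gives a representation $F_w$ of its Galois group. Sums of local terms are always taken over places up to Galois conjugacy.

## §1. Swan characters

In this section $k$ is algebraically closed.

### 1.1. Definitions

Let $V$ be a representation of $G_w$. We define $\lambda'_w(V)\in R(S_w)$. For horizontal $w$ put
$$
\lambda'_w(V)=-\nu_w[V^{P'_w}].
$$

Let $w=(x,y)$ be vertical. The pro-$p$-group $S_w$ acts on $z$ through a finite group $A$ of translations, and $A=1$ unless $y=\infty$. Put $\kappa_0=\kappa^A$. The preimage of $S_w$ in $G_w/Q_w$ is a subgroup of index $|A|$ in $S_w\times G_{\kappa_0}$. Induce $V^{Q_w}$ to this product and write the result as $\bigoplus_\rho\rho\otimes M_\rho$, where $\rho$ runs over the irreducible representations of $S_w$. Put
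$$
\lambda'_w(V)=\nu_w[V^{P'_w}]-\sum_\rho(\operatorname{Sw}M_\rho+\nu_w\dim M_\rho)[\rho].
$$

In both cases $\lambda'_w(V)$ is invariant under $H_w$. We set
$$
\lambda_w(V)=\sum_{\gamma\in G_K/P_KH_w}\gamma\cdot\operatorname{Ind}_{S_w}^{P_K}\lambda'_w(V)\in R_p(K).
$$

### 1.2. Expression through ramification numbers

For horizontal $w$, let $s_w$ be the constant function $-\nu_w$ on $P_w$.

For vertical $w$, choose a finite extension $\kappa'/\kappa$ inside $\kappa^{\rm sep}$, stable under $G_w$, whose wild inertia group acts trivially on $V^{Q_w}$. Let $m$ be the prime-to-$p$ part of $[\kappa':\kappa]$, and let $\pi$ be a prime element of $\kappa'$. For $g\in P_w$ put
$$
s_w(g)=\nu_w+\frac{j(g)}m,\qquad
j(g)=\begin{cases}\operatorname{ord}_{\kappa'}(g\pi/\pi-1),&g|_{\kappa'}\ne1,\\ -1-\operatorname{ord}_{\kappa'}dz,&g|_{\kappa'}=1.\end{cases}
$$
This function is invariant under conjugation by $G_w$.

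**Proposition 1.2.** *The character of $\lambda'_w(V)$ at $\tau\in S_w$ is the mean value of $s_w(g)\operatorname{tr}(g|V)$ over the elements $g\in P_w$ above $\tau$. In particular, $\lambda_w$ defines a homomorphism $R_p(K_w)\to R_p(K)$.*

*Proof.* The mean value of $\operatorname{tr}(g|V)$ is $\operatorname{tr}(\tau|V^{P'_w})$. This settles the horizontal case and the first term in the vertical one.

The line $C_x/A$ has a coordinate $Z$ which is a separable additive polynomial in $z$. So $dZ$ is a constant multiple of $dz$, and $j$ is the function of 0.2 for $\bar G=\operatorname{Gal}(\kappa'/\kappa_0)$. By (2), the second term has character
$$
\frac1{|\bar G|}\sum_{g\in\bar G_1}j(g)\operatorname{tr}\Bigl((\tau,g)\Bigm|\bigoplus\rho\otimes M_\rho\Bigr)
=\frac{|A|}{|\bar G|}\sum_{g\in\bar G_1,\ g|_\kappa=\tau|_\kappa}j(g)\operatorname{tr}\bigl((\tau,g)\bigm|V^{Q_w}\bigr).
$$
The last sum has $|\bar G|/(m|A|)$ terms, and a trace on $V^{Q_w}$ is the mean value over $Q_w$ of traces on $V$. This proves the formula.

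It shows that $\lambda_w(V)$ depends only on the restriction of $V$ to $P_w$. It remains to recall that $R(K_w)\to R_p(K_w)$ is onto. ∎

### 1.3. Conductors of chains

For a chain $w$ over $K_0$ put
$$
\lambda_w=\lambda_{w_1}\circ\dots\circ\lambda_{w_n}\colon R_p(K_w)\to R_p(K_0).
$$
Put $a_w(V)=\dim\lambda_w(V)$. If $K_0$ has rank one, put also $\operatorname{sw}_w(V)=\operatorname{Sw}\lambda_w(V)$.

Given $V$, choose $s_n=s_{w_n}$ for $V$, then $s_{n-1}=s_{w_{n-1}}$ for $\lambda_{w_n}(V)$, and so on. Regard all of them as functions on $P_w$. Let $d_w$ be the product of the indices $(G_{K_{j-1}}:P_{K_{j-1}}H_{w_j})$.

**Proposition 1.3.** *For any locally constant $G_{K_0}$-invariant function $s_0$ on $P_{K_0}$,*
$$
\int_{P_{K_0}}s_0(\tau)\operatorname{tr}(\tau|\lambda_wV)\,d\tau=d_w\int_{P_w}s_0(g)s_1(g)\cdots s_n(g)\operatorname{tr}(g|V)\,dg .
$$

*Proof.* Apply Frobenius reciprocity and Proposition 1.2 at each step. ∎

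For $s_0=1$ the left side is $a_w(V)$. If $s_0$ is the Swan character of a large Galois extension of $K_0$ divided by its tame degree, the left side is $\operatorname{sw}_w(V)$. In both cases the right side is therefore independent of the fields $\kappa'$ and is an integer. These are the analogues of the theorems of Herbrand and Hasse–Arf.

## §2. Coverings of the line over a local field

Let $K$ be any local field. Let $U=\mathbb P^1_K\setminus\Sigma$, where $\Sigma$ is finite, contains $\infty$ and has at least three geometric points. Let $M/K(t)$ be a finite Galois extension, unramified over $U$. Put
$$
G=\operatorname{Gal}(MK^a/K^a(t)),\qquad\Gamma=\operatorname{Aut}(MK^a/K(t)).
$$
Let $Y$ be the smooth projective curve over $K^a$ with function field $MK^a$, marked by the points above $\Sigma$. The moduli stack of stable marked curves is proper [Kn]. Hence $Y$ has a unique stable marked model $\mathcal Y$ over $O$, and $\Gamma$ acts on it. Put $\mathcal X=\mathcal Y/G$. The index $s$ denotes closed fibres.

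### 2.1. The skeleton

**Lemma 2.1.1.** *No element of $G$ interchanges the branches at a node of $\mathcal Y_s$. The stabilizer in $G$ of a smooth unmarked point is a $p$-group.*

*Proof.* The group $G$ acts freely on the unmarked points of $Y$. Suppose that $\sigma$ interchanges the branches at a node with étale local equation $uu'=c$. Then $\sigma u-u$ has a simple zero on each branch. So it cuts out a finite flat $O$-scheme of degree 2 in the henselization. Since $u$ is injective on the $O$-points through the node, $\sigma$ fixes an unmarked point of $Y$, which is impossible.

Suppose that $\sigma$ has order prime to $p$ and fixes a smooth unmarked point. By averaging we find a local parameter $u$ with $\sigma u=\zeta u$. The section $u=0$ is fixed, whence $\sigma=1$. ∎

**Lemma 2.1.2.** *The scheme $\mathcal X$ is a semistable model of $\mathbb P^1$, in which the points of $\Sigma$ reduce to distinct smooth points. A point of $\mathcal Y_s$ is a node if and only if its image is a node.*

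*Proof.* Finitely generated flat $O$-algebras are finitely presented and coherent, so the quotient is finitely presented. It is flat and proper. An invariant function divisible by $c\in O$ on $\mathcal Y$ is divisible by $c$ on $\mathcal X$. Hence $\mathcal X_s$ is reduced.

Thus $\mathcal X_s$ is a connected reduced curve of arithmetic genus zero. It is therefore a tree of projective lines whose singularities are unions of coordinate axes. Its points and branches are the $G$-orbits of points and branches of $\mathcal Y_s$. So each point has at most two branches, and Lemma 2.1.1 gives the rest. ∎

The components of $\mathcal X_s$ are the lines $C_x$ for finitely many discs $x$, which we call *vertices*. Branches of $\mathcal X_s$ are vertical places. Contracting the tree onto $C_x$, we see that $\infty\in C_x$ is the point leading to the section $t=\infty$. Consequently:

- the two branches at a node have opposite signs $\nu$;
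- the branch at a marked point has the same sign as the corresponding horizontal place;
- the branch at any other point has sign $1$.

In the first two cases we call the two places *adjacent*.

Let $\eta\in\mathcal Y_s$ lie above the point in question. For suitable prolongations, the groups $G_w$ of two adjacent places have the same image in $\Gamma$, namely the stabilizer of $\eta$. Indeed, $\Gamma$ preserves signs, and distinct marked points have distinct reductions. Hence the groups $P_w$ also have the same image, and the groups $H_w$ coincide.

### 2.2. Discs outside the skeleton

**Lemma 2.2.** *Let $x$ be a disc which is not a vertex. Let $C'$ be the residue curve of a prolongation of $v_x$ to $MK^a$. Then $C'\simeq\mathbb P^1$. There is a set $T\subset C'$ of one or two points, fixed pointwise by the stabilizer of $C'$ in $\Gamma$, which contains the only point $\infty'$ above $\infty$. If $|T|=1$, the stabilizer of $C'$ in $G$ is a $p$-group.*

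*Proof.* Add to $\Sigma$ the conjugates of the points $a$ and $a+c$ of $x$. We get new models $\mathcal Y'$ and $\mathcal X'$, for which $x$ is a vertex. So $C'$ is a component of $\mathcal Y'_s$, and the map $\mathcal Y'\to\mathcal Y$ contracts it to a point $\eta$. The fibre above $\eta$ is a tree of projective lines.

If $\eta$ is smooth and unmarked, this tree is attached to the rest of $\mathcal Y'_s$ at one point. Let $T$ consist of the point of $C'$ leading there. The stabilizer of $C'$ in $G$ is a $p$-group by Lemma 2.1.1.

Otherwise the tree contains a unique string of lines joining the two branches at $\eta$, or the branch and the old marked section. Its ends cannot be interchanged by $\Gamma$. If $C'$ belongs to the string, let $T$ consist of the two points leading to the ends. If not, let $T$ consist of the point leading to the string. In the latter case the stabilizer of $C'$ in $G$ fixes three points on a line of the string. So it lies in the inertia group of that line, which is a $p$-group.

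The path in $\mathcal X'_s$ from $C_x$ to the section $\infty$ lifts to $\mathcal Y'_s$, starting at any given point of $C'$ above $\infty$. The lift ends at an old marked point, so its starting point lies in $T$. The points above $\infty$ form one orbit, and $T$ is fixed pointwise; hence there is only one. ∎

Let $C''\to C_x$ be the maximal separable subcovering of $C'\to C_x$. The lemma shows that it is the quotient of an affine line by translations if $|T|=1$, and a tame Kummer covering if $|T|=2$.

### 2.3. Nearby cycles

Let $F$ be lisse on $U$. Choose $M$ so that it trivializes the reduction of a lattice in $F$. On $Y$, every finite quotient of this lattice is then a successive extension of constant sheaves.

We recall the cohomology of the Milnor fibres of $\mathcal Y/O$ with coefficients in $\mathbb Z/\ell$. At a smooth point the fibre is acyclic. At a node, or at a smooth point with a section removed, it has $H^0=\mathbb Z/\ell$, $H^1=\mathbb Z/\ell(-1)$ and no other cohomology. The group $H^1$ is generated by the Kummer class of a local parameter $u$. See [SGA, XIII, XV], and [O, §6] for the passage to an arbitrary base.

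Let $\Psi$ be the complex of nearby cycles on $\mathcal X_s$ of the extension of $F$ by zero. For a vertex $x$, let $C_x^*$ be $C_x$ without nodes and marked points.

**Proposition 2.3.**

1. *On $C^*_x$ the complex $\Psi$ is a sheaf $W_x$. For every $w=(x,y)$, its restriction to $\kappa$ is $F_w^{Q_w}$. Its stalk at $y\in C_x^*$ is $F_w^{\Delta_w}=F_w^{P'_w}$.*
2. *The stalk of $\Psi$ is zero at a marked point, and is $R\Gamma(\Delta_w,F_w)$ at a node with a branch $w$.*
3. *For adjacent places, the complexes $R\Gamma(\Delta_w,F_w)$ have isomorphic cohomology as $H_w$-modules, and the classes $[F_w^{P'_w}]\in R(S_w)$ are equal.*

*Proof.* We compute on $\mathcal Y$ and take $G$-invariants, which is exact. By dévissage from constant sheaves, the nearby cycles on $\mathcal Y_s$ vanish at marked points and form a lisse sheaf of rank $\operatorname{rk}F$ on the smooth unmarked locus. In particular, at a point $\eta$ of this locus $\Delta_w$ acts on $F_w$ through the stabilizer of $\eta$ in $G$, a $p$-group. This gives 1 and the first part of 2.

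At a node or a marked point, consider the Milnor fibre with the marked section removed. The spectrum of the henselization of $K^a(Y)$ at either of the two adjacent places maps to it. The value of $u$ generates the value group of this field modulo its divisible part. So the map induces an isomorphism on cohomology for $\mathbb Z/\ell$, and then for $F$ by dévissage. This proves 2 and the first part of 3.

Finally, the character of $F_w$ on $P_w$ is the Brauer character of the reduction of the lattice, which comes from $\Gamma$. By 2.1, adjacent places have the same image of $P_w$ in $\Gamma$. ∎

Proper base change now gives
$$
[R\Gamma_c(U,F)]=\sum_{\text{vertices }x}[R\Gamma_c(C^*_x,W_x)]+\sum_{\text{nodes}}[R\Gamma(\Delta_w,F_w)].\tag{4}
$$
Here and below, a sum over a set with a Galois action means the sum, over the orbits, of the classes induced from the stabilizers.

## §3. The conductor formula for a curve

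In this section $k$ is algebraically closed. We say that a class in $R_p(K)$ is *split* by a Galois extension of a subfield of $K$ if it comes from the image of $P_K$ in the group of that extension.

### 3.1. Finiteness

**Proposition 3.1.** *Let $E$ be a field, $M/E(t)$ a finite Galois extension, and $\Sigma\subset\mathbb P^1_E$ a finite closed set. There is a finite Galois extension $E'/E$ with the following properties for every local field $K\supset E$ with algebraically closed residue field.*

1. *For all but finitely many vertical places $w$ over $K$, the map $\lambda_w$ kills all classes split by $M$.*
2. *If $w$ is vertical, or horizontal and in $\Sigma$, then $\lambda_w$ takes classes split by $M$ to classes split by $E'$.*

*Proof.* Enlarge $\Sigma$ so that §2 applies to $MK/K(t)$. For $w=(x,y)$ and a class split by $M$, we may take for $\kappa'$ in 1.2 the local field of $C''$, the separable part of a residue curve above $C_x$.

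If $y\ne\infty$ and $C''\to C_x$ is unramified above $y$, then $\kappa'=\kappa$ and $P_w$ acts trivially on this field. So $j=-1$ and $s_w=0$. This leaves finitely many places on each vertex.

Let $x$ not be a vertex, and apply Lemma 2.2. If $|T|=2$, then $P_w$ fixes two points of $C''$ and hence acts trivially on it. The extension $\kappa'/\kappa$ is tame, so $j=-m\nu_w$ and $s_w=0$. If $|T|=1$, only $y=\infty$ remains. There $m=1$, $\operatorname{ord}_{\kappa'}dz=-2$, and $P_w$ acts on $C''$ by translations. So $j=1$ identically, and again $s_w=0$. This proves 1.

The curve $Y$ with its marked points comes from an algebraic closure of $E$, independently of $K$. Choose a proper scheme $B$ over $\mathbb Z$ with a finite surjective map to the moduli stack of stable marked curves [LM, 16.6]. Choose a finite normal extension $E''/E$ such that $ME''$ is the function field of a smooth geometrically connected $E''$-form of $Y$, the marked points are rational, and the moduli point lifts to $B(E'')$. Let $E'$ be the separable closure of $E$ in $E''$.

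For any $K$, the model $\mathcal Y$ is then defined over the valuation ring of $KE''$. Let $N=P_K\cap G_{KE'}$, and lift $N$ to $\Gamma$ by letting it act trivially on $M$. It acts trivially on $\mathcal Y_s$. So, for a place $w$ on a vertex or in $\Sigma$, the group $N$ lies in the image of $P_w$. Translation by $N$ preserves both $s_w$ and the character of a class split by $M$. By Proposition 1.2, $\lambda'_w$ of such a class comes from $S_w/N$. Since $N$ is normal in $G_K$, assertion 2 follows. ∎

### 3.2. The formula

**Proposition 3.2.** *Let $F$ be lisse on a dense open $U\subset\mathbb A^1_K$. Then*
$$
[R\Gamma_c(U,F)]=\sum_w\lambda_w(F_w)\quad\text{in }R_p(K),
$$
*where $w$ runs over all vertical places and over the horizontal places outside $U$.*

*Proof.* Removing a closed point from $U$ subtracts the induced class of the stalk from both sides. So we may assume that we are in the setting of 2.3. By the preceding proof, only the places on the vertices and in $\Sigma$ contribute.

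Choose finite sets $B_x\subset C_x$, compatibly with $G_K$, containing the nodes, the marked points, the points where $W_x$ is not lisse, and all $y$ with $\lambda'_{(x,y)}(F_{(x,y)})\neq0$. The stabilizer of $x$ in $P_K$ acts on $C_x\setminus B_x$ by translations. Push $W_x$ forward to the quotient, which is an open subset of an affine line, and apply (1) to each isotypic component. The local representations that occur are induced from the representations $\bigoplus\rho\otimes M_\rho$ of 1.1. Hence
$$
[R\Gamma_c(C_x\setminus B_x,W_x)]=\sum_{w=(x,y),\ y\in B_x}\bigl(\lambda'_w(F_w)-\nu_w[F_w^{P'_w}]\bigr).
$$

Substitute this in (4), and examine the terms $-\nu_w[F_w^{P'_w}]$ using 2.1 and Proposition 2.3.

- At a point of $B_x\cap C_x^*$ the term cancels the stalk of $W_x$.
- At a node the two terms cancel each other.
- At a marked point the term equals $\lambda'$ of the adjacent horizontal place.

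Finally, the last sum in (4) vanishes in $R(P_K)$. Indeed, $R\Gamma(\Delta_w,F_w)$ is computed by an $S_w$-equivariant endomorphism of $F_w^{P'_w}$. ∎

## §4. Local constants

In this section the residue fields are finite.

### 4.1. Definitions

Put $\mathcal D(K)=R(K)/J^2R(K)$, and let $\mathbb L$ be the class of $\overline{\mathbb Q}_\ell(-1)$. For a finite extension $k'/k$, every character of $G_{k'}$ extends to $G_k$. So $J$ generates the corresponding ideal for $k'$. Hence any $R(k)$-linear map $R(K_w)\to\mathcal D(K)$ factors through $\mathcal D(K_w)$, and induction acts on the groups $\mathcal D$.

For a representation $V$ of $G_w$ put $\langle V\rangle=\operatorname{Ind}_{H_w}^{G_K}[(V^{ss})^{\Delta_w}]$. The inertia group acts on $V^{ss}$ through a finite quotient. Therefore
$$
\operatorname{Ind}_{H_w}^{G_K}[R\Gamma(\Delta_w,V)]=(1-\mathbb L)\langle V\rangle .\tag{5}
$$
Tate twists act freely on the set of irreducible representations, so $1-\mathbb L$ is not a zero divisor in $R(K)$. By Proposition 2.3, $\langle F_w\rangle$ is thus the same for adjacent places.

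Let $x$ be a disc with stabilizer $H_x\subset G_K$, and put $I_x=H_x\cap I_K$. The quotient of $C_x\setminus\{\infty\}$ by $H_x$ is an affine line over a finite field. Fix a coordinate $Z$ on it, once and for all, for each orbit of discs.

Let $W$ be an $H_x$-equivariant lisse sheaf, either on a small dense open subset of $C_x$, or on the union of the schemes $\operatorname{Spec}\kappa$ over one orbit of points. Push it forward to $C_x/I_x$. The group $I_x$ now acts trivially on the base and quasi-unipotently on the sheaf. After passing to the graded pieces of an equivariant filtration, it acts through a finite quotient. The result then decomposes as
$$
\bigoplus_\rho\operatorname{Ind}_{H_\rho}^{H_x}(\tilde\rho\otimes N_\rho).
$$
Here $\rho$ runs over the irreducible representations of $I_x$ with finite image, up to conjugacy. The group $H_\rho$ is the stabilizer of $\rho$, and $\tilde\rho$ is an extension of $\rho$ to $H_\rho$; it exists because $H_\rho/I_x\simeq\hat{\mathbb Z}$. The sheaf $N_\rho$ lives on the corresponding part of the $Z$-line over the finite field $k_\rho=(k^a)^{H_\rho}$.

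For $w=(x,y)$, apply this to the sheaf induced from $V^{Q_w}$, and put
$$
E_w(V)=\sum_\rho\operatorname{Ind}_{H_\rho}^{G_K}\Bigl(\tilde\rho\cdot\sum_{y'}e_{y'}(N_\rho)\Bigr)\in\mathcal D(K),
$$
where $y'$ runs over the closed points of $\mathbb P^1_{k_\rho}$ below the orbit of $y$. Since $e_{y'}$ is $R(k_\rho)$-linear, $E_w$ does not depend on the choice of $\tilde\rho$ and is $R(k)$-linear.

Define $\mu_w\colon\mathcal D(K_w)\to\mathcal D(K)$ by the following table.

| | $\nu_w=1$ | $\nu_w=-1$ |
|---|---|---|
| $w$ vertical | $E_w(V)+\langle V\rangle$ | $E_w(V)-\mathbb L\langle V\rangle$ |
| $w$ horizontal | $-\langle V\rangle$ | $\mathbb L\langle V\rangle$ |

To treat constructible sheaves, we also admit a closed point $w$ of $\mathbb A^1_K$ as a *degenerate place*. For it, $K_w$ is the residue field of the point and $\mu_w$ is induction.

Group the places into *blocks*. A block is one of the following:

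- all vertical places on one orbit of discs;
- a closed point of $\mathbb A^1_K$ together with the horizontal place at this point;
- the horizontal place $\infty$.

The symbol $\sum^\flat$ means that we sum first inside each block and then over the blocks. Its use includes the assertion that each of these sums has finitely many non-zero terms.

### 4.2. The product formula for a curve

**Proposition 4.2.** *For any constructible sheaf $F$ on $\mathbb A^1_K$,*
$$
[R\Gamma_c(\mathbb A^1,F)]={\sum_w}^\flat\mu_w(F_w)\quad\text{in }\mathcal D(K).
$$

*Proof.* The formula is clear for sheaves with finite support. So let $F$ be the extension by zero of a lisse sheaf on $U$, as in 2.3. The block of a closed point of $U$ contributes zero.

Let $x$ be any disc. Making $x$ a vertex, as in Lemma 2.2, we get an equivariant sheaf $W_x$, lisse on a small dense open $C^\circ\subset C_x\setminus\{\infty\}$, whose local representations are the $F_w^{Q_w}$. By 0.2, $\mu_w(F_w)=0$ for $y\in C^\circ$. Formula (3) for the sheaves $N_\rho$ shows that the block of $x$ contributes
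$$
\operatorname{Ind}_{H_x}^{G_K}[R\Gamma_c(C^\circ,W_x)]+\sum_{y\notin C^\circ,\ y\ne\infty}\langle F_{(x,y)}\rangle-\mathbb L\langle F_{(x,\infty)}\rangle,\tag{6}
$$
where $y$ is taken modulo $H_x$.

Suppose that $x$ is not a vertex, and use the notation of Lemma 2.2. Each subtree attached to $C'$ outside $T$ contains only new marked points. Forget all but one of them in each such subtree. These subtrees then contract to smooth points, and $F$ is lisse on the corresponding Milnor fibres. As in Proposition 2.3, the nearby cycles are therefore lisse on $C'\setminus T$, with pro-$\ell$ geometric monodromy.

If $|T|=1$, it follows that $W_x$ extends to a lisse sheaf on $\mathbb A^1$, trivialized by a covering which is again $\mathbb A^1$. Its only compactly supported cohomology is $H^2_c=F_w^{\Delta_w}(-1)$, where $w=(x,\infty)$. So (6) is zero.

If $|T|=2$, then $W_x$ extends to a tame lisse sheaf on $\mathbb G_m$. For $w$ at either end, $R\Gamma_c(\mathbb G_m,W_x)\simeq R\Gamma(\Delta_w,F_w)[-1]$. By (5), both ends have the same class $b=\langle F_w\rangle$, and (6) equals $-(1-\mathbb L)b+b-\mathbb Lb=0$.

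Now sum (6) over the vertices. At points of $C_x^*$ the terms $\langle F_w\rangle$ are the stalks of $W_x$. The two branches at a node contribute $(1-\mathbb L)\langle F_w\rangle$. The term at a marked point cancels that of the adjacent horizontal place. By (5), the total is the right side of (4). ∎

## §5. Global formulas

### 5.1. Admissible sheaves

A *tower* over $K_0$ is a sequence $U_0=\operatorname{Spec}K_0,\ U_1,\dots,U_n=U$, where $U_j$ is dense and open in $U_{j-1}\times\mathbb A^1$. A sheaf $F$ on $U_n$ is *admissible* if it is lisse and, when $n>0$, all the sheaves $R^if_!F$ are admissible on $U_{n-1}$; here $f$ is the projection. A chain *belongs to* the tower if each horizontal $w_j$ lies outside the fibre of $U_j$ over $K_{j-1}$.

**Lemma 5.1.** *Any constructible sheaf on $\mathbb A^n_{K_0}$ is admissible on some tower. For any constructible sheaf $F$ on a separated $K_0$-scheme $X$ of finite type, $[R\Gamma_c(X,F)]$ is a finite sum of classes $[R\Gamma_c(U,F')]$. Here each $F'$ is admissible on a tower, and is a finite direct image of the restriction of $F$ to a stratum of $X$.*

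*Proof.* Take a dense open set on which the sheaf is lisse. Apply induction to $\bigoplus R^if_!F$, and restrict to the preimage of the resulting $U_{n-1}$. For the second assertion, map a dense affine open subset of $X$ finitely onto an affine space. Apply the first assertion to the direct image, and use induction on $\dim X$. ∎

### 5.2. Main theorems

**Theorem 1.** *Let $K_0$ be a local field of any rank with algebraically closed residue field. Let $F$ be admissible on a tower $U$. Then*
$$
[R\Gamma_c(U,F)]=\sum_w\lambda_w(F_w)\quad\text{in }R(P_{K_0}),
$$
*where $w$ runs over the chains belonging to the tower. Only finitely many terms are non-zero. In particular,*
$$
\chi_c(U,F)=\sum_wa_w(F_w),
$$
*and, if $K_0$ has rank one,*
$$
\sum_i(-1)^i\operatorname{Sw}H^i_c(U,F)=\sum_w\operatorname{sw}_w(F_w).
$$
*The terms are the integers given by Proposition 1.3.*

*Proof.* We first prove by induction on $n$ the following assertion. For any finite Galois extension $M$ of $K_0(t_1,\dots,t_n)$, the map $\lambda_w$ kills all classes split by $M$, for all but finitely many chains belonging to the tower.

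Apply Proposition 3.1 with $E=K_0(t_1,\dots,t_{n-1})$, taking for $\Sigma$ the complement of the generic fibre of $U$. Write $w=(u,w_n)$. The map $\lambda_{w_n}$ takes classes split by $M$ to classes split by one extension $E'$, which does not depend on $u$. By induction, only finitely many $u$ can contribute. For each of them, only finitely many $w_n$ can contribute, by the first part of Proposition 3.1. This proves the assertion.

It applies to $F$. Indeed, if $M$ trivializes the reduction of a lattice in $F$, then the monodromy over $M$ is pro-$\ell$, so all the $F_w$ are split by $M$.

The formula is trivial for $n=0$. For $n>0$, the Leray spectral sequence and induction give
$$
[R\Gamma_c(U,F)]=\sum_u\lambda_u\Bigl(\sum_i(-1)^i[(R^if_!F)_u]\Bigr).
$$
By base change, the inner sum is the class of the cohomology of the fibre of $U$ over $K_u$. Proposition 3.2 for the field $K_u$ identifies it with $\sum_{w_n}\lambda_{w_n}(F_{(u,w_n)})$. ∎

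By Lemma 5.1, this computes the Euler characteristic and the conductor of any constructible sheaf on any variety. For a $p$-adic field one takes for $K_0$ its maximal unramified extension.

In the next theorem chains may contain degenerate places. Such a chain $w$ lies over a point $\xi$ of $\mathbb A^n_{K_0}$. The field $K_w$ is a henselization of the residue field of $\xi$, and its rank exceeds that of $K_0$ by the dimension of the closure of $\xi$. Put $\mu_w=\mu_{w_1}\circ\dots\circ\mu_{w_n}$. These maps are defined independently of any sheaf or stratification.

**Theorem 2.** *Let $K_0$ be a local field of any rank with finite residue field. For every closed subscheme $X\subset\mathbb A^n_{K_0}$ and every constructible sheaf $F$ on $X$,*
$$
[R\Gamma_c(X,F)]={\sum_{w_1}}^\flat\cdots{\sum_{w_n}}^\flat\mu_w(F_w)\quad\text{in }\mathcal D(K_0).
$$
*Only chains lying over points of $X$ contribute.*

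*Proof.* Extend $F$ by zero, and let $f\colon\mathbb A^n\to\mathbb A^{n-1}$ be the projection. By induction the formula holds for each $R^if_!F$, and hence for their alternating sum. For a chain $u$ of length $n-1$, base change and Proposition 4.2 give
$$
\sum_i(-1)^i[(R^if_!F)_u]={\sum_{w_n}}^\flat\mu_{w_n}(F_{(u,w_n)})\quad\text{in }\mathcal D(K_u).
$$
Apply $\mu_u$ and sum over $u$. ∎

For $K_0=\mathbb F_q$, put $\varepsilon=\det(-\mathrm{Fr})^{-1}$. For a non-archimedean locally compact field $K_0$, let $\varepsilon$ be Deligne's constant $\varepsilon_0(\,\cdot\,,\psi,dx)$ of the semisimplification [D, §5]. In both cases a twist by an unramified character $\chi$ multiplies $\varepsilon(V)$ by a power of $\chi(\mathrm{Fr})$, and the exponent is unchanged by such twists. So $\varepsilon$ is trivial on $J^2R(K_0)$. We define the *local constant* of a representation $V$ of the higher local field $K_w$ by
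$$
\varepsilon_w(V)=\varepsilon(\mu_wV).
$$
It is multiplicative in exact sequences.

**Corollary.** *In both cases, with the order of multiplication prescribed in Theorem 2,*
$$
\prod_i\varepsilon\bigl(H^i_c(X,F)\bigr)^{(-1)^i}={\prod_{w_1}}^\flat\cdots{\prod_{w_n}}^\flat\varepsilon_w(F_w).\qquad∎
$$

### 5.3. Examples

Let $k$ be algebraically closed, and let $\mathcal L(h)$ be the Artin–Schreier sheaf of a function $h$.

1. Let $K_0=k$ and $n=1$. At a point $y\notin U$, the vertical and the horizontal term add up to $-(\operatorname{Sw}_yF+\nu_y\operatorname{rk}F)$. Theorem 1 becomes formula (1).

2. Let $K_0=k((\pi))$ and $F=\mathcal L(ct^m+g)$ on $\mathbb A^1$, where $c,g\in K_0$, $c\ne0$, $m\ge2$ and $p\nmid m$. The covering has good reduction on the disc $x=\{v(ct^m)\ge0\}$. The only non-zero term is at $w=(x,\infty)$, and it equals $-(m-1)[\mathcal L(g)]$. So $\operatorname{sw}_w(F_w)=-(m-1)\operatorname{Sw}\mathcal L(g)$.

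3. Let $K_0=k$ and $F=\mathcal L(t_1^at_2^m+t_1^b)$ on $\mathbb G_m\times\mathbb A^1$, where $m\ge2$, $b\ge1$ and $p\nmid mb$. By the previous example, only two chains can contribute. The chain starting with the horizontal place $t_1=0$ gives $m-1$. The chain starting with the vertical place $t_1=\infty$ gives $(b-1)(m-1)$. Thus $\chi_c=b(m-1)$.

## References

[A] V. A. Abrashkin, *Ramification theory for higher dimensional local fields*, Contemp. Math. **300** (2002), 1–16.

[AS] A. Abbes, T. Saito, *Ramification of local fields with imperfect residue fields*, Amer. J. Math. **124** (2002), 879–920.

[D] P. Deligne, *Les constantes des équations fonctionnelles des fonctions L*, Lecture Notes in Math. **349** (1973), 501–597.

[E] H. Epp, *Eliminating wild ramification*, Invent. Math. **19** (1973), 235–249.

[Gr] M. Groechenig, *Higher de Rham epsilon factors*, arXiv:1807.03190.

[Gu] Q. Guignard, *Geometric local ε-factors in higher dimensions*, arXiv:1908.05888.

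[H] R. Huber, *Swan representations associated with rigid analytic curves*, J. Reine Angew. Math. **537** (2001), 165–234.

[I] L. Illusie, *Théorie de Brauer et caractéristique d'Euler–Poincaré (d'après P. Deligne)*, Astérisque **82–83** (1981), 161–172.

[Is] I. M. Isaacs, *Character theory of finite groups*, Academic Press, 1976.

[K] K. Kato, *Vanishing cycles, ramification of valuations, and class field theory*, Duke Math. J. **55** (1987), 629–659.

[KS1] K. Kato, T. Saito, *Ramification theory for varieties over a perfect field*, Ann. of Math. **168** (2008), 33–96.

[KS2] K. Kato, T. Saito, *Ramification theory for varieties over a local field*, Publ. Math. IHÉS **117** (2013), 1–178.

[Kn] F. Knudsen, *The projectivity of the moduli space of stable curves II*, Math. Scand. **52** (1983), 161–199.

[L] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS **65** (1987), 131–210.

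[LM] G. Laumon, L. Moret-Bailly, *Champs algébriques*, Springer, 2000.

[O] F. Orgogozo, *Modifications et cycles proches sur une base générale*, Int. Math. Res. Not. (2006).

[R] L. Ramero, *Local monodromy in non-archimedean analytic geometry*, Publ. Math. IHÉS **102** (2005), 167–280.

[Ra] M. Raynaud, *Spécialisation des revêtements en caractéristique p > 0*, Ann. Sci. École Norm. Sup. **32** (1999), 87–126.

[S] J.-P. Serre, *Corps locaux*, 2nd ed., Hermann, 1968.

[Sa] T. Saito, *The characteristic cycle and the singular support of a constructible sheaf*, Invent. Math. **207** (2017), 597–695.

[SGA] P. Deligne, N. Katz, *Groupes de monodromie en géométrie algébrique (SGA 7 II)*, Lecture Notes in Math. **340**, 1973.

[V] I. Vidal, *Théorie de Brauer et conducteur de Swan*, J. Algebraic Geom. **13** (2004), 349–391.

[XZ] L. Xiao, I. Zhukov, *Ramification of higher local fields, approaches and questions*, Algebra i Analiz **26** (2014), no. 5, 1–63.

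[Z] I. Zhukov, *On ramification theory in the imperfect residue field case*, arXiv:math/0201238.
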